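# Capacitated Facility Location in Almost-linear Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give an $O(1)$-approximation for metric facility location with hard, non-uniform capacities that runs in almost-linear time. On the shortest-path metric of a graph of size $m$, it takes $m^{1+o(1)}$ time and violates no capacity. To our knowledge, no constant-factor algorithm with subquadratic running time was known. The result extends to universal facility location and to metrics with sparse spanners.

The algorithm solves $O(\log m)$ minimum-cost flow problems and makes all other decisions through the lazily maintained nearest-center labels of Jiang, Jin, Lou and Lu. The main new ingredient of the analysis is a locality lemma for optimal partial matchings.

## 1 Introduction

In capacitated facility location (CFL), we are given clients and candidate facilities in a metric space. Facility $s$ has an opening cost $f_s$ and a capacity $u_s$, and can be opened at most once. We must open a set $S$ and choose an assignment $\sigma$ that sends at most $u_s$ clients to each $s\in S$, so as to minimize
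$$\sum_{s\in S}f_s+\sum_{j}\mathrm{dist}(j,\sigma(j)).$$

We ask how fast a constant approximation can be computed. A constant is the right target, since the problem is APX-hard even without capacities [GK99]. Without capacities, near-linear time on graphs has been known since the work of Thorup [Tho04].

With capacities, the benchmark is the easier task of assigning clients to a *given* set of facilities. This is a minimum-cost flow problem, which can now be solved in almost-linear time [CKL+22, BCK+23]. The question is whether the facilities can also be *chosen* within that time.

**Local search under capacities.** The natural LP for CFL has an unbounded integrality gap, and for many years local search was the only route to a constant ratio [KPR00, PTW01, MP03, ZCY05]. The best ratio is $5+\varepsilon$ [BGG12]; see [Dab26] for a recent account. In these algorithms, a single pass over the candidate moves solves a flow problem for every closed facility. The later LP-based algorithms [ASS17, Kao23] use a relaxation of exponential size. Both approaches are far from linear time.

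For uncapacitated clustering, Jiang, Jin, Lou and Lu [JJLL25] recently brought local search down to almost-linear time. Their work does not consider capacities.

### 1.1 Our results

We match the flow benchmark. Throughout, input numbers are polynomially bounded integers.

**Theorem 1.1** (CFL on graphs; see Theorem 4.1). *There is a randomized $O(1)$-approximation for CFL on graphs of size $m$, with arbitrary opening costs, demands and hard capacities. It runs in time $m^{1+o(1)}$ and succeeds with high probability.*

The ratio we prove is 2898, and we have not optimized it. The improvement is in the running time: when time is no concern, [BGG12] remains better.

**Beyond the basic problem.** The same bounds hold for universal facility location, where a facility's cost is any nondecreasing function of its load (Corollary 5.1). We also obtain an $O(1)$-approximation for hard-capacitated $k$-median that opens $O(k)$ centers (Corollary 5.2). Table 1 lists the consequences for other metrics.

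| metric | ratio | running time | reference |
|---|---|---|---|
| graph of size $m$ | $O(1)$ | $m^{1+o(1)}$ | Theorem 4.1 |
| general, $n_c$ client and $n_f$ facility locations | $O(1)$ | $(n_cn_f)^{1+o(1)}$ | Corollary 5.3 |
| | $5+\varepsilon$ | polynomial | [BGG12] |
| $n$ points in Euclidean $\mathbb R^d$ | $O(c)$ | $d\,n^{1+1/c^2+o(1)}$ | Corollary 5.3 |
| $n$ points, doubling dimension $\mathrm{ddim}$ | $O(1)$ | $2^{O(\mathrm{ddim})}n^{1+o(1)}$ | Corollary 5.3 |

*Table 1: Algorithms for CFL. The aspect ratio is assumed to be polynomial.*

### 1.2 Technical contributions

#### 1.2.1 Global and local steps

The algorithm of [JJLL25] accepts a swap only if its relative gain is proportional to the fraction of the graph it touches. It also changes a nearest-center label only if the change lowers a potential by enough to pay for itself. On a graph with small hop diameter, such lazy labels stay accurate.

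With capacities, a swap can push clients along chains of full facilities, so even a small gain may touch the whole graph. We therefore use the labels but not swaps. Our algorithm has two kinds of steps.

- A *global* step is a flow computation. We take one only to double the penalty for leaving a client unserved, so $O(\log m)$ of them suffice.
- A *local* step is a lazy label update, paid for by the potential. These steps make every decision about facilities. They count the unserved clients around each facility, and they merge underused facilities.

#### 1.2.2 Dual ascent over priced matchings

At penalty $\mu$, the unserved clients bid for the facilities within distance $O(\mu)$. When a facility's accumulated bids exceed its opening cost, it becomes available at price $\mu$ per unit of capacity. We then double $\mu$ and recompute an optimal partial matching. In the end, a full facility is paid for by its price. We merge the partly used ones until they are paid for by well-separated representatives.

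**Avoiding a logarithmic loss.** At one penalty level, alternating paths charge the unserved clients to the optimum. But the same optimal edges can be charged at every level, which gives only an $O(\log m)$ ratio. Our locality lemma (Lemma 4.5) bounds the charge of a region, *summed over all levels*, by the optimal cost near that region. We apply it to regions that overlap at most three times.

**Inflated prices.** A price can far exceed the facility's true cost per unit. For full facilities that the optimum also opens, the analysis resets the price to zero. This keeps the final matching optimal, and the optimum pays for those facilities directly.

### 1.3 Further related works

Several ingredients come from earlier work.

- The bids follow Jain and Vazirani [JV01]. Truncating them at the capacity follows Carnes and Shmoys [CS15], who treat a single demand point.
- Partial assignments and alternating paths from the residual demand appear in [ASS17]. Greedy refilling inside clusters appears in [LSS12].
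- Lemma 2.1 is a form of Shapley's comparative statics for assignments [Sha62]. The counting estimator is Cohen's [Coh97].
- The labels are the insertion part of the structure in [JJLL25]. Amortizing over label changes goes back to Even and Shiloach [ES81].

Recent polynomial-time results include a $(3+\varepsilon)$-approximation for uniform opening costs [FW26] and a constant ratio for CFL with outliers [Dab26].

## 2 Preliminaries

**The problem.** The graph $G=(V,E,w)$ is connected and undirected, with positive integer weights and shortest-path metric $\mathrm{dist}$. Each vertex has a nonnegative integer demand, which may be split among facilities. Each facility $s\in F$ sits at a vertex and has integers $u_s\ge1$ and $f_s\ge0$. Several facilities may share a vertex.

Let $m=|V|+|E|+|F|$. All numbers are at most $m^{O(1)}$. The total demand $D\ge1$ is at most the total capacity. We output the open facilities and an integral flow that routes the demand to them. We write $B(v,r)$ for the closed ball of radius $r$ around $v$.

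**Priced matchings.** We view each unit of demand as a *client* and each unit of capacity as a *slot*, identified with its location. The algorithm stores only their counts. For a matching $M$ between clients and slots, $U(M)$ is the set of unserved clients. A slot that $M$ does not cover is *free*.

Given prices $p_s\in[0,\infty]$, inherited by the slots of $s$, and a penalty $\mu$, define
$$\mathrm{val}_{p,\mu}(M)=\sum_{(j,i)\in M}\big(\mathrm{dist}(j,i)+p_i\big)+\mu\,|U(M)|.$$
A minimizer is called *$(p,\mu)$-optimal*.

Let $N$ be another matching and let $j\in U(M)$. The *$N$-path of $j$* starts at $j$. It alternately follows an $N$-edge to a slot and an $M$-edge to a client, for as long as possible. It ends either at a client that $N$ does not cover or at a slot that is free in $M$. It may consist of $j$ alone. The paths of distinct clients of $U(M)$ are disjoint, since they lie in distinct components of $M\triangle N$.

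The next two lemmas are proved in Appendix A.

**Lemma 2.1** (Monotonicity). *Let $M$ be $(p,\mu)$-optimal. Let $\mu'\ge\mu$ and $p'\le p$, where $p$ and $p'$ are finite on the same facilities. Then some $(p',\mu')$-optimal matching covers every client that $M$ covers. If $p'=p$, it can be chosen to cover every slot that $M$ covers as well.*

**Lemma 2.2** (Paths). *Let $M$ be $(p,\mu)$-optimal and let $j\in U(M)$.*

1. *If $s$ has a free slot, then $\mathrm{dist}(j,s)\ge\mu-p_s$.*
2. *Suppose the $N$-path of $j$ ends at a slot $i$. Let its $N$-edges have total length $a$ and its $M$-edges total length $b$. Then $a-b+p_i\ge\mu$.*
3. *There is a $2$-Lipschitz function $Q$ on $V$ with $Q(j)=0$, with $Q(v)\ge\mathrm{dist}(j,v)$ for all $v$, and with $Q(j')\le Q(i')$ for all $(j',i')\in M$.*

By item 3, $Q$ increases along the path of $j$ only on $N$-edges, and by at most twice their length.

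**Tools.** We use two known algorithms.

**Proposition 2.3** ([BCK+23]). *In a network with $m$ arcs and polynomially bounded integer costs, demands, and lower and upper capacities, an integral minimum-cost flow can be found in time $m^{1+o(1)}$.*

**Proposition 2.4** ([EN19, Theorem 3.8]; see [JJLL25, Section 5.1]). *In time $m^{1+o(1)}$ one can, with constant probability, compute a graph $G'$ on $V$ with $m^{1+o(1)}$ edges and the same distances as $G$, with the following property. Every pair $u,v$ is joined by a path of at most $\beta=m^{o(1)}$ edges and length at most $\frac65\mathrm{dist}(u,v)$.*

## 3 Data Structure for Local Steps

The structure works on $G'$ with a threshold $0<\theta\le m^{O(1)}$. It maintains a growing set $C$ of centers and, for each vertex $v$, a center $\mathsf c[v]$ and a label $\mathsf d[v]$. Initially $C=\varnothing$ and $(\mathsf c[v],\mathsf d[v])=(\bot,2\theta)$. Let $\eta=1/(10\beta)$.

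### 3.1 The operation insert

> **insert$(x)$.** Add $x$ to $C$. If $\mathsf d[x]>0$, set $(\mathsf c[x],\mathsf d[x])\gets(x,0)$ and push $x$ on a stack. While the stack is nonempty, pop a vertex $v$ and scan its edges $(u,v)$. Whenever $\mathsf d[u]>(1+\eta)(\mathsf d[v]+w(u,v))$, set $(\mathsf c[u],\mathsf d[u])\gets(\mathsf c[v],\ \mathsf d[v]+w(u,v))$ and push $u$.

**Lemma 3.1** (insert; after [JJLL25]). *Any sequence of at most $m$ insertions takes total time $m^{1+o(1)}$. After each insertion, every vertex $v$ satisfies:*

1. *if $\mathsf d[v]\le\theta$, then $\mathsf c[v]\in C$ and $\mathrm{dist}(v,\mathsf c[v])\le\theta$;*
2. *if $\mathrm{dist}(v,C)\le\frac34\theta$, then $\mathsf d[v]\le\theta$.*

*Proof.* Every changed label $\mathsf d[v]$ is the length of a walk from $\mathsf c[v]$ to $v$. This gives item 1.

After each insertion, all edges satisfy $\mathsf d[u]\le(1+\eta)(\mathsf d[v]+w(u,v))$. Indeed, this holds initially. It can break only when $\mathsf d[v]$ drops, and then $v$ is pushed and later scanned. Apply the inequality along the path of Proposition 2.4 from the center nearest to $v$. This gives
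$$\mathsf d[v]\le(1+\eta)^\beta\cdot\tfrac65\,\mathrm{dist}(v,C)\le\tfrac43\,\mathrm{dist}(v,C),$$
which proves item 2.

Each change sets a label to $0$ or divides it by more than $1+\eta$, and a changed nonzero label is at least $1$. So each vertex changes $O(\beta\log m)$ times. Each change causes one scan of that vertex's edges. ∎

### 3.2 The operation count

**Lemma 3.2** (count). *Given a set $U$ of clients and a radius $\theta$, in time $m^{1+o(1)}$ one can compute numbers $\hat y(v)$ such that, with high probability, for all $v$,*
$$|U\cap B(v,\tfrac34\theta)|\le\hat y(v)\le2\,|U\cap B(v,\theta)|.$$

*Proof.* We run $O(\log m)$ independent trials. In a trial, each vertex that holds clients of $U$ draws an exponential rank whose rate is their number. We insert these vertices into a fresh structure by increasing rank. Let $\tau(v)$ be the rank of the insertion after which $\mathsf d[v]\le\theta$ first holds, or $\infty$ if it never does.

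By Lemma 3.1, $\tau(v)$ is at least the least rank in $B(v,\theta)$ and at most the least rank in $B(v,\frac34\theta)$. The least rank in a ball with $y$ clients is exponential with rate $y$. It falls below $\ln2/(\sqrt2\,y)$ with probability less than $0.39$. It exceeds $\sqrt2\ln2/y$ with probability less than $0.39$.

Let $\bar\tau(v)$ be the median over the trials, and output $\hat y(v)=\sqrt2\ln2/\bar\tau(v)$. A Chernoff bound gives the claim. Since $0.39<\frac12$, ranks with $O(\log m)$ bits suffice. ∎

### 3.3 The operation pool

**Lemma 3.3** (pool). *Given an ordered list of facilities and a radius $\theta$, in time $m^{1+o(1)}$ one can partition the list into pools with the following properties. Each pool lies within distance $\theta$ of its first member, called its leader. Distinct leaders are more than $\frac34\theta$ apart.*

*Proof.* Scan the list with a fresh structure. If $\mathsf d[s]\le\theta$, put $s$ in the pool of $\mathsf c[s]$. Otherwise make $s$ a leader and insert it. Both properties follow from Lemma 3.1. ∎

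## 4 Dual Ascent for Capacitated Facility Location

**Theorem 4.1.** *In time $m^{1+o(1)}$ one can compute a feasible solution that, with high probability, has the following guarantee. For every feasible solution with opening cost $f^*$ and connection cost $c^*$, its cost is at most $59f^*+2898c^*$.*

We first multiply all weights and opening costs by $9D$. Put $\mu_\ell=2^\ell$ and $r_\ell=\mu_\ell/24$, and write $U_\ell=U(M_\ell)$.

> **Algorithm ascend-and-merge.**
>
> 1. Set $M_0\gets\varnothing$. Every facility is *unripe*, with $p_s=\ell_s=\infty$.
> 2. For $\ell=0,1,\dots$, while $U_\ell\neq\varnothing$:
>    - (a) Compute $\hat y\gets\text{count}(U_\ell,3r_\ell)$.
>    - (b) For each unripe $s$, let $\mathrm{bid}_\ell(s)=\mu_\ell\min\{u_s,\hat y(s)\}$. If $\sum_{k\le\ell}\mathrm{bid}_k(s)>f_s$, declare $s$ *ripe* and set $\ell_s\gets\ell$ and $p_s\gets\mu_\ell$.
>    - (c) Let $M_{\ell+1}$ minimize $\mathrm{val}_{p,\mu_{\ell+1}}$ among the matchings that cover all clients and slots covered by $M_\ell$.
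> 3. Let $M_L$ be the last matching and $x_s$ its load on $s$. Call $s$ *saturated* if $x_s=u_s$, and *light* if $0<x_s<u_s$.
> 4. For each $\ell$, list the light facilities of price $\mu_\ell$ by nonincreasing opening cost, and run pool with radius $\mu_\ell/2$.
> 5. Redistribute the total load of each pool by filling its members one after another.
> 6. Open the facilities with positive load, and assign the clients to them optimally.

Until Section 4.4, we assume that Proposition 2.4 and all calls to count succeed. From now on, $p$ denotes the final prices.

Fix a feasible reference solution with open set $S^*$ and matching $M^*$. Let $c_j^*$ be the connection cost of client $j$ in it. Let $Z$ be the set of saturated facilities in $S^*$, and define the *priced cost*
$$P=\sum_{(j,i)\in M_L}\mathrm{dist}(j,i)+\sum_{s\notin Z,\ x_s>0}p_sx_s.$$

Theorem 4.1 rests on two lemmas, proved in Sections 4.2 and 4.3.

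**Lemma 4.2** (Priced cost). $P\le18f^*+582c^*+2D$.

**Lemma 4.3** (Leaders). *The leaders have total opening cost at most $4f^*+1152c^*+2D$.*

### 4.1 Invariants of the ascent

Define $a_\ell(s)=\min\{u_s,\ |U_\ell\cap B(s,r_\ell)|\}$.

**Lemma 4.4** (Invariants).

1. *Each $M_\ell$ is $(p,\mu_\ell)$-optimal, and $L=O(\log m)$.*
2. *If $s$ is ripe, then $f_s<2p_su_s$ and $f_s<2\sum_{\ell\le\ell_s}\mu_\ell|U_\ell\cap B(s,3r_\ell)|$. Moreover, $U_{\ell_s}$ meets $B(s,p_s/8)$.*
3. *Every facility satisfies $\sum_{1\le\ell\le\min\{\ell_s,L\}}\mu_\ell\,a_\ell(s)\le2f_s$.*
4. *If $\ell>\ell_s$ and $s$ has a free slot in $M_\ell$, then every client of $U_\ell$ is at distance at least $\mu_\ell/2$ from $s$. In particular, $a_\ell(s)=0$.*

*Proof.* **Item 1.** Vacating a slot of price at least $\mu$ never increases $\mathrm{val}_{p,\mu}$. So a matching that is optimal at penalty $\mu_\ell$ stays optimal when more facilities receive prices of at least $\mu_\ell$.

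The matching $M_0$ is optimal at $\mu_0$. Suppose $M_\ell$ is optimal at $\mu_\ell$ for the prices after step 2(b). By Lemma 2.1, the covering constraints in step 2(c) cost nothing, so $M_{\ell+1}$ is optimal at $\mu_{\ell+1}$. By the first observation, it stays optimal under all later prices.

Once $\mu_\ell$ exceeds every $f_s$ and twelve times the diameter, all facilities ripen. If a client were still unserved at level $\ell+1$, some slot would be free. This would contradict Lemma 2.2(1).

**Item 2.** We have $f_s<\sum_{\ell\le\ell_s}\mathrm{bid}_\ell(s)$. Each bid is at most $\mu_\ell u_s$ and at most $2\mu_\ell|U_\ell\cap B(s,3r_\ell)|$. This gives both inequalities. The bid at level $\ell_s$ is positive, and $3r_{\ell_s}=p_s/8$. This gives the last statement.

**Item 3.** We have $U_\ell\subseteq U_{\ell-1}$ and $r_\ell\le\frac34\cdot3r_{\ell-1}$. Hence $\mu_\ell a_\ell(s)\le2\,\mathrm{bid}_{\ell-1}(s)$. The bids made before level $\ell_s$ sum to at most $f_s$.

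**Item 4.** Apply Lemma 2.2(1) with $p_s\le\mu_\ell/2$. ∎

### 4.2 Bounding the priced cost

**Lemma 4.5** (Locality). *Fix prices $p'$. For $1\le\ell\le k$, let $M'_\ell$ be $(p',\mu_\ell)$-optimal, with unserved set $U'_\ell$. Let $X$ be a set of clients, let $\rho>0$, and let $Y$ be the set of clients within distance $\rho$ of $X$.*

*Suppose $Y$ is partitioned into $Y^0$ and $Y^1$, and all of $Y^0$ can be matched at total cost at most $\Gamma$, counting both distances and prices. Then*
$$\sum_{\ell=1}^k\mu_\ell\,|U'_\ell\cap X|\le2\Big(1+\frac{2\mu_k}{\rho}\Big)\Gamma+2\mu_k|Y^1|.$$

*Proof.* Let $g(\mu)$ be the minimum of $\mathrm{val}_{p',\mu}$ in the instance whose only clients are those of $Y^0$. Then $0\le g(\mu)\le\Gamma$.

Fix $\ell$, and let $N$ attain $g(\mu_\ell)$. Consider the $N$-paths, with respect to $M'_\ell$, of the clients $j\in U'_\ell\cap X$. We classify them by where they end.

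1. *At a client of $Y^1$.* There are at most $|Y^1|$ such paths.
2. *At a client outside $Y$.* The end is more than $\rho$ away from $j$. By Lemma 2.2(3), the path's $N$-edges have total length more than $\rho/2$. The total length of $N$ is at most $\Gamma$, so there are at most $2\Gamma/\rho$ such paths.
3. *At a client of $Y^0$.* That client is unserved in $N$.
4. *At a slot.* Every client on the path has an $N$-edge, so it lies in $Y^0$. Modify $N$ by replacing the path's $N$-edges with its $M'_\ell$-edges. This leaves $j$ unserved. By Lemma 2.2(2), it does not increase the value.

Make all the replacements of type 4. The resulting matching still attains $g(\mu_\ell)$. It has one unserved client on each path of type 3 or 4, so it has at least $|U'_\ell\cap X|-|Y^1|-2\Gamma/\rho$ unserved clients. Evaluating it at penalty $\mu_{\ell-1}=\mu_\ell/2$ gives
$$g(\mu_\ell)-g(\mu_{\ell-1})\ge\frac{\mu_\ell}{2}\Big(|U'_\ell\cap X|-|Y^1|-\frac{2\Gamma}{\rho}\Big).$$
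Sum over $\ell$. The left side telescopes to at most $\Gamma$, and $\sum_{\ell\le k}\mu_\ell/2\le\mu_k$. ∎

*Proof of Lemma 4.2.* Let $p'$ be zero on $Z$ and equal to $p$ elsewhere. Let $h(\mu)=\min_M\mathrm{val}_{p',\mu}(M)$.

Passing from $p$ to $p'$ lowers the value of any matching by at most $\sum_{s\in Z}p_su_s$. It lowers the value of $M_L$ by exactly that amount. So $M_L$ is $(p',\mu_L)$-optimal, and $P=h(\mu_L)$.

By Lemma 2.1, for each $\ell$ there is a $(p',\mu_\ell)$-optimal matching whose unserved set $U'_\ell$ is contained in $U_\ell$. Keeping this matching as the penalty doubles shows that $h(\mu_{\ell+1})\le h(\mu_\ell)+\mu_\ell|U'_\ell|$. Since $h(\mu_1)\le2D$,
$$P\le2D+\sum_{\ell=1}^{L-1}\mu_\ell|U'_\ell|.\tag{1}$$

Let $A=S^*\setminus Z$, and define
$$\varphi(v)=\min_{s\in A}\max\{2f_s/u_s,\ 24\,\mathrm{dist}(v,s)\}.$$
This function is $24$-Lipschitz, or identically $\infty$ if $A=\varnothing$. We split the sum in (1) according to whether a client $j\in U'_\ell$ has $\varphi(j)<\mu_\ell$.

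**Case 1: $\varphi(j)<\mu_\ell$.** A facility $s\in A$ is not saturated, so it has a free slot at every level. Lemma 4.4(3,4) then gives $\sum_{\ell=1}^{L}\mu_\ell a_\ell(s)\le2f_s$.

If $\varphi(j)<\mu_\ell$, some $s\in A$ has $\mathrm{dist}(j,s)<r_\ell$ and $\mu_\ell u_s>2f_s$. The latter forces $a_\ell(s)<u_s$. Hence $a_\ell(s)$ counts all of $U_\ell\cap B(s,r_\ell)$, including $j$. The contribution of this case is at most
$$\sum_{s\in A}\sum_{\ell=1}^{L}\mu_\ell a_\ell(s)\le2f^*.$$

**Case 2: $\varphi(j)\ge\mu_\ell$.** Define the bands
$$X_k=\{j:\mu_k\le\varphi(j)<\mu_{k+1}\}\quad(1\le k\le L-2),\qquad X_{L-1}=\{j:\varphi(j)\ge\mu_{L-1}\}.$$
The contribution of this case is $\sum_k\sum_{\ell=1}^{k}\mu_\ell|U'_\ell\cap X_k|$.

Apply Lemma 4.5 to $X_k$ with $\rho=\mu_k/48$, and call its neighborhood $Y_k$. Let $Y_k^0$ consist of the clients of $Y_k$ that $M^*$ assigns to $Z$, and let $Y_k^1$ be the rest. Since $p'$ is zero on $Z$, we may take $\Gamma=\sum_{j\in Y_k^0}c_j^*$. The contribution is therefore at most
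$$194\sum_k\sum_{j\in Y_k^0}c_j^*+2\sum_k\mu_k|Y_k^1|.\tag{2}$$

If $j\in Y_k$, the Lipschitz bound gives $\mu_k\le2\varphi(j)$. If also $k\le L-2$, it gives $\mu_k>\frac25\varphi(j)$. The interval $(\frac25\varphi(j),2\varphi(j)]$ contains at most three powers of two. Moreover, if $\mu_{L-1}\le\frac25\varphi(j)$, then $j$ lies in no $Y_k$ with $k\le L-2$. Hence $j$ lies in at most three sets $Y_k$, and $\sum_{k:\,j\in Y_k}\mu_k\le4\varphi(j)$.

A client that $M^*$ assigns to $Z$ thus contributes at most $582c_j^*$ to (2). A client that $M^*$ assigns to $s\in A$ contributes at most $8\varphi(j)\le16f_s/u_s+192c_j^*$, and there are at most $u_s$ such clients. So (2) is at most $16f^*+582c^*$.

Adding the two cases to (1) proves the lemma. ∎

### 4.3 Bounding the cost of the leaders

**Claim 4.6.** *The balls $B(b,p_b/6)$ around the leaders $b$ are pairwise disjoint.*

*Proof.* Two leaders of the same price $\mu$ are more than $3\mu/8>\mu/3$ apart, by Lemma 3.3.

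Now let $p_b<p_{b'}=\mu_\ell$. By Lemma 4.4(2), some $j\in U_\ell$ is within distance $\mu_\ell/8$ of $b'$. The leader $b$ is light, so it has a free slot in $M_\ell$. By Lemma 4.4(4), $\mathrm{dist}(j,b)\ge\mu_\ell/2$. Hence $\mathrm{dist}(b,b')\ge3\mu_\ell/8>(p_b+p_{b'})/6$. ∎

Fix a leader $b$, a level $1\le\ell\le\ell_b$, and a client $j\in U_\ell\cap B(b,3r_\ell)$. The matching $M^*$ covers all clients. So the $M^*$-path of $j$ with respect to $M_\ell$ ends at a slot of some $s\in S^*$ that is free in $M_\ell$. Call the path *short* if $\mathrm{dist}(j,s)\le r_\ell$, and *long* otherwise.

Call a client $j'$ *eligible for $(b,\ell)$* if
$$\mathrm{dist}(j',b)\le4r_\ell\quad\text{and}\quad\mathrm{dist}(j',b)+c^*_{j'}>r_\ell/8.$$

**Claim 4.7.** *On a long path, the clients $j'$ eligible for $(b,\ell)$ satisfy $\sum_{j'}\min\{r_\ell,2c^*_{j'}\}\ge r_\ell/2$.*

*Proof.* Write $r=r_\ell$, and take $Q$ from Lemma 2.2(3). Along the path, $Q$ goes from $0$ to more than $r$, and it increases only on $M^*$-edges. Hence $[0,r]$ is covered by the intervals $[Q(j'),Q(i')]$ of those $M^*$-edges $(j',i')$ on the path that have $Q(j')\le r$. For such an edge, $\mathrm{dist}(j,j')\le r$, so $\mathrm{dist}(j',b)\le4r$.

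Since $Q$ is $2$-Lipschitz, it varies by at most $r/2$ on $B(b,r/8)$. So the edges with both ends in that ball together cover length at most $r/2$. Every other edge in the cover has an eligible client $j'$, and it covers at most $\min\{r,2c^*_{j'}\}$ of $[0,r]$. ∎

*Proof of Lemma 4.3.* By Lemma 4.4(2), the leaders cost at most $2T$, where
$$T=\sum_b\sum_{\ell\le\ell_b}\mu_\ell\,|U_\ell\cap B(b,3r_\ell)|.$$
For $\ell\le\ell_b$ we have $4r_\ell\le p_b/6$. By Claim 4.6, each client therefore appears in $T$ for at most one leader, and is eligible for at most one leader. In particular, level $0$ contributes at most $D$. At each level $\ell\ge1$, the contribution is $\mu_\ell$ times the number of paths, and these paths are disjoint.

**Short paths.** At most $a_\ell(s)$ short paths of level $\ell$ end at $s$. By Lemma 4.4(4), none does when $\ell>\ell_s$. By Lemma 4.4(3), the short paths contribute at most $2f^*$ in total.

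**Long paths.** By Claim 4.7, a long path of level $\ell$ can pay its $\mu_\ell=24r_\ell$ by charging $48\min\{r_\ell,2c^*_{j'}\}$ to each eligible client $j'$ on it. Fix a client $j'$. It is charged at most once per level, and always for the same leader $b$.

Put $t=\mathrm{dist}(j',b)$ and $c=c^*_{j'}$. Eligibility means $t/4\le r_\ell<8(t+c)$.

- If $t\ge c$, then $r_\ell\in[t/4,16t)$. This allows at most six levels, so the terms $\min\{r_\ell,2c\}$ sum to at most $12c$.
- If $t<c$, then $r_\ell<16c$. At most three levels have $r_\ell\ge2c$, and the smaller radii sum to at most $4c$. The terms sum to at most $10c$.

So the long paths contribute at most $48\cdot12c^*=576c^*$. Hence $T\le D+2f^*+576c^*$. ∎

### 4.4 Performance guarantees

*Proof of Theorem 4.1.* **Feasibility and cost.** The matching $M_L$ serves every client, and step 5 respects the capacities. A pool of price $\mu$ has diameter at most $\mu$. So step 5 raises the connection cost by at most $\sum_{s\text{ light}}p_sx_s$, and step 6 can only lower it.

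The open facilities are of four kinds.

- Those in $Z$ cost at most $f^*$ in total.
- Any other saturated facility costs less than $2p_sx_s$, by Lemma 4.4(2).
- A facility that is full after step 5 costs less than twice its price times its new load. Prices are equal within a pool, so these cost at most $2\sum_{s\text{ light}}p_sx_s$ in total.
- Each pool has at most one partly filled member. By the order in step 4, it costs no more than the pool's leader.

By Lemmas 4.2 and 4.3, the total cost is at most
$$3P+f^*+(4f^*+1152c^*+2D)\le59f^*+2898c^*+8D.$$
After scaling, our cost, $f^*$ and $c^*$ are all multiples of $9D$. So the term $8D$ can be dropped.

**Running time.** Step 2(c) is a minimum-cost flow problem of size $O(m)$, built as follows.

- Each vertex supplies its demand, and a new sink absorbs $D$ units.
- Each edge becomes two opposite arcs of cost $w$ and capacity $D$.
- Each ripe $s$ has an arc to the sink of cost $p_s$. Its lower bound is the load of $s$ in $M_\ell$, and its capacity is $u_s$.
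- Each vertex has an arc to the sink of cost $\mu_{\ell+1}$. Its capacity is the number of clients of $U_\ell$ at that vertex.

Every matching allowed in step 2(c) gives a flow whose cost equals its value. Conversely, path decomposition turns an integral flow into an allowed matching of no larger value, with the same loads and unserved counts. The algorithm needs only these loads and counts.

Step 6 is one more flow problem. In all, we make $O(\log m)$ calls to Proposition 2.3 and to Lemmas 3.2 and 3.3, in total time $m^{1+o(1)}$.

**Success probability.** Each call to count uses fresh randomness, so a run succeeds with constant probability. We make $O(\log m)$ independent runs and stop any run that exceeds the time bound. Step 6 gives the exact cost of each solution, and we return the cheapest. If no run finishes, we open all facilities. ∎

## 5 Applications

### 5.1 Other objectives

In universal facility location [MP03], a facility with load $x$ costs $g_s(x)$, where $g_s$ is nondecreasing and $g_s(0)=0$. We assume oracle access to $g_s$, and that its values are polynomially bounded integers or $\infty$.

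**Corollary 5.1.** *Universal facility location on graphs has a $2898$-approximation that runs in time $m^{1+o(1)}$ and succeeds with high probability.*

*Proof.* By binary search, find the largest load $y_{-1}\le D$ of cost $0$. For $0\le k\le O(\log m)$, find the largest load $y_k\le D$ of cost at most $2^k$. Replace $s$ by a copy of cost $0$ and capacity $y_{-1}$, and by copies of cost $2^k$ and capacity $y_k-y_{k-1}$. Omit the copies of capacity zero.

A load $x$ fits into the cheapest copies at total cost at most $4g_s(x)$. Conversely, if the most expensive open copy has index $k$, the load is at most $y_k$. Its true cost is then at most the cost of that copy. Apply Theorem 4.1, noting that $4\cdot59\le2898$. ∎

**Corollary 5.2.** *For $k$-median on graphs with hard, non-uniform capacities, in time $m^{1+o(1)}$ one can find, with high probability, at most $60k$ centers that respect the capacities and have cost $O(1)$ times the optimum with $k$ centers.*

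*Proof.* Multiply the weights by $60k$, and let $c^*$ be the resulting optimum. For each power of two $\lambda\le m^{O(1)}$, run Theorem 4.1 with all opening costs equal to $\lambda$. Among the solutions with at most $60k$ centers, return the one with the least connection cost.

If $c^*=0$, the run with $\lambda=1$ has total cost at most $59k$. It has at most $59k$ centers and connection cost zero. Otherwise, some $\lambda$ satisfies $2898c^*\le\lambda k<5796c^*$. That run has total cost at most $60\lambda k=O(c^*)$, so it has at most $60k$ centers. ∎

### 5.2 Other metric spaces

A *$t$-spanner* of a finite metric is a graph on its points whose distances are at least the metric distances and at most $t$ times them.

**Corollary 5.3.** *Suppose all nonzero distances are at least $1$ and polynomially bounded. Then the bounds attributed to this corollary in Table 1 hold with high probability, for every constant $c\ge1$.*

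*Proof.* Take a $t$-spanner and round its weights up to integers, which at most doubles them. Theorem 4.1 on this graph gives an $O(t)$-approximation in the metric. It remains to choose the graph.

- In a general metric, use the complete bipartite graph between client and facility locations. It preserves all client–facility distances, which are the only ones the objective uses.
- In $\mathbb R^d$, an $O(c)$-spanner with $n^{1+1/c^2+o(1)}$ edges can be built with high probability in time $d\,n^{1+1/c^2+o(1)}$ ([HIS13]; see [JJLL25, Section 5.2]).
- In a doubling metric, a $2$-spanner with $2^{O(\mathrm{ddim})}n$ edges can be built in time $2^{O(\mathrm{ddim})}n\log n$ [Sol14]. ∎

## References

- [ASS17] H.-C. An, M. Singh, O. Svensson. LP-based algorithms for capacitated facility location. *SIAM J. Comput.*, 2017.
- [BCK+23] J. van den Brand, L. Chen, R. Kyng, Y. P. Liu, R. Peng, M. Probst Gutenberg, S. Sachdeva, A. Sidford. A deterministic almost-linear time algorithm for minimum-cost flow. *FOCS*, 2023.
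- [BGG12] M. Bansal, N. Garg, N. Gupta. A 5-approximation for capacitated facility location. *ESA*, 2012.
- [CKL+22] L. Chen, R. Kyng, Y. P. Liu, R. Peng, M. Probst Gutenberg, S. Sachdeva. Maximum flow and minimum-cost flow in almost-linear time. *FOCS*, 2022.
- [Coh97] E. Cohen. Size-estimation framework with applications to transitive closure and reachability. *J. Comput. Syst. Sci.*, 1997.
- [CS15] T. Carnes, D. Shmoys. Primal-dual schema for capacitated covering problems. *Math. Program.*, 2015.
- [Dab26] R. Dabas. A constant-factor approximation for capacitated facility location with outliers. arXiv:2611.04094, 2026.
- [EN19] M. Elkin, O. Neiman. Hopsets with constant hopbound, and applications to approximate shortest paths. *SIAM J. Comput.*, 2019.
- [ES81] S. Even, Y. Shiloach. An on-line edge-deletion problem. *J. ACM*, 1981.
- [FW26] Z. Friggstad, P. Wu. Multiple swap local search approximations for uniform-cost capacitated facility location with extensions to outliers. arXiv:2610.41187, 2026.
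- [GK99] S. Guha, S. Khuller. Greedy strikes back: improved facility location algorithms. *J. Algorithms*, 1999.
- [HIS13] S. Har-Peled, P. Indyk, A. Sidiropoulos. Euclidean spanners in high dimensions. *SODA*, 2013.
- [JJLL25] S. H.-C. Jiang, Y. Jin, J. Lou, P. Lu. Local search for clustering in almost-linear time. arXiv, April 2025.
- [JV01] K. Jain, V. Vazirani. Approximation algorithms for metric facility location and $k$-median problems using the primal-dual schema and Lagrangian relaxation. *J. ACM*, 2001.
- [Kao23] M.-J. Kao. On the integrality gap of MFN relaxation for the capacitated facility location problem. *SODA*, 2023.
- [KPR00] M. Korupolu, C. G. Plaxton, R. Rajaraman. Analysis of a local search heuristic for facility location problems. *J. Algorithms*, 2000.
- [LSS12] R. Levi, D. Shmoys, C. Swamy. LP-based approximation algorithms for capacitated facility location. *Math. Program.*, 2012.
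- [MP03] M. Mahdian, M. Pál. Universal facility location. *ESA*, 2003.
- [PTW01] M. Pál, É. Tardos, T. Wexler. Facility location with nonuniform hard capacities. *FOCS*, 2001.
- [Sha62] L. Shapley. Complements and substitutes in the optimal assignment problem. *Naval Res. Logist. Quart.*, 1962.
- [Sol14] S. Solomon. From hierarchical partitions to hierarchical covers: optimal fault-tolerant spanners for doubling metrics. *STOC*, 2014.
- [Tho04] M. Thorup. Quick $k$-median, $k$-center, and facility location for sparse graphs. *SIAM J. Comput.*, 2004.
- [ZCY05] J. Zhang, B. Chen, Y. Ye. A multiexchange local search algorithm for the capacitated facility location problem. *Math. Oper. Res.*, 2005.

## Appendix A: Missing Proofs in Section 2

### A.1 Proof of Lemma 2.1

Among the $(p',\mu')$-optimal matchings, choose $M'$ to minimize $|M\triangle M'|$. For a component $K$ of $M\triangle M'$, put
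$$\Delta=\mathrm{val}_{p,\mu}(M\triangle K)-\mathrm{val}_{p,\mu}(M),\qquad\Delta'=\mathrm{val}_{p',\mu'}(M')-\mathrm{val}_{p',\mu'}(M'\triangle K).$$
Then $\Delta\ge0$ by the optimality of $M$, and $\Delta'<0$ by the choice of $M'$.

Both quantities measure the effect of replacing the $M$-edges of $K$ by its $M'$-edges. So $\Delta'-\Delta$ is a sum over the endpoints of $K$, with these terms:

| endpoint | covered only by $M$ | covered only by $M'$ |
|---|---|---|
| client | $\mu'-\mu$ | $-(\mu'-\mu)$ |
| slot $i$ | $p_i-p'_i$ | $-(p_i-p'_i)$ |

Suppose some client is covered only by $M$. It is an endpoint of a path $K$. By parity, the other endpoint is a slot covered only by $M$ or a client covered only by $M'$. In both cases $\Delta'\ge\Delta$, a contradiction.

Now suppose $p'=p$ and some slot is covered only by $M$. The other endpoint of its path is a client covered only by $M$ or a slot covered only by $M'$. Again $\Delta'\ge\Delta$, a contradiction. ∎

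### A.2 Proof of Lemma 2.2

For item 1, matching $j$ to the free slot changes the value by $\mathrm{dist}(j,s)+p_s-\mu$. For item 2, switching $M$ along the path changes the value by $a-b+p_i-\mu$. Both changes are nonnegative, since $M$ is optimal.

For item 3, consider sequences $j_0=j$ and $(j_1,i_1),\dots,(j_k,i_k)\in M$ with $k\ge0$. Define the weight of such a sequence as
$$\sum_{t=1}^k\big(\mathrm{dist}(j_{t-1},i_t)-\mathrm{dist}(j_t,i_t)\big).$$

Every weight is nonnegative. If no pair repeats, the weight is the change in value when each $j_{t-1}$ moves to $i_t$ and $j_k$ becomes unserved. If a pair repeats, take two closest repetitions. The part between them is a cyclic reassignment of clients among occupied slots. It has nonnegative weight, so we can remove it and use induction.

Let $\delta(v)$ be the infimum, over all sequences, of the weight plus $\mathrm{dist}(j_k,v)$. Then $\delta\ge0$, $\delta(j)=0$, and $\delta$ is $1$-Lipschitz. For $(j',i')\in M$, appending this pair to a sequence shows that
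$$\delta(j')\le\delta(i')-\mathrm{dist}(j',i').$$

Set $Q(v)=\mathrm{dist}(j,v)+\delta(v)$. This function is $2$-Lipschitz, vanishes at $j$, and is at least $\mathrm{dist}(j,v)$. The last display and the triangle inequality give $Q(j')\le Q(i')$. ∎
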